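\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\hh}{\widehat{h}}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}

\begin{document}

\title[On points of small canonical height]{On points of small canonical height\\ in number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any fixed rational map, a number field of degree $d$ contains only $O(d^{3/2}\log 2d)$ points of canonical height at most $1/(35\sqrt d)$. The counting theorems of Masser and Baker stop at height $c/d$. As an application we obtain the exponent $1/2+\varepsilon$ in the Galois case of the Lehmer problem for every elliptic curve. No exponent below $1/2$ is valid for all curves.
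\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Lehmer's problem \cite{Le} asks whether an algebraic number of degree $d$ and positive height must have height at least $c/d$. The same question is open for elliptic curves and, more generally, for the canonical heights of rational maps. Much of what is known in these settings comes from counting: one shows that a field of degree $d$ contains few points of small height, and that one very small point would produce too many.

Let $k$ be a number field, let $f\in k(z)$ have degree at least $2$, and let $\hh_f$ be its canonical height \cite{CS}. Throughout, $K$ is a finite extension of $k$ and $d=[K:\Q]$. Put
\begin{equation*}
N_f(K,h)=|\{x\in\PP^1(K):\hh_f(x)\leq h\}|.
\end{equation*}
The map $z^2$ gives the Weil height. If $f$ is the duplication map on the $x$-coordinate of an elliptic curve $E/k$, then $\hh(P)=\hh_f(x(P))$ is the N\'eron--Tate height, in the normalization that we shall use.

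\begin{defn}
An exponent $\theta>0$ is {\rm admissible} for $f$ if there are $c,A>0$ such that $N_f(K,cd^{-\theta})\leq (2d)^A$ for every finite extension $K$ of $k$.
\end{defn}

In 1989 Masser \cite{Ma} proved for elliptic curves that
\begin{equation}\label{masser}
N_f(K,c/d)\ll_f d\log 2d
\end{equation}
for some $c=c(f)>0$, and Baker \cite{Ba} extended this to all rational maps. Thus $\theta=1$ is always admissible. Smaller exponents are available in the presence of additional structure. For $z^2$ and for elliptic curves with complex multiplication, where Frobenius can be lifted, they follow from the work of Amoroso--David \cite{AD} and David--Hindry \cite{DH}. For elliptic curves with non-integral $j$-invariant, Hindry--Silverman \cite{HS} and David \cite{Da} gain a power of $d$ from a place of multiplicative reduction. For an arbitrary rational map, or even an arbitrary elliptic curve, we know of no earlier admissible exponent below $1$. The value $1$ is critical, since it is the exponent in Lehmer's problem itself.

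Our main result shows that $\theta=1/2$ is admissible for every $f$.

\begin{thm}\label{main}
For every finite extension $K$ of $k$ and every integer $1\leq m\leq (d+1)/2$ we have
\begin{equation*}
N_f\Big(K,\frac{1}{35}\sqrt{\frac md}\,\Big)\ll_{f,k}\Big(\frac{17d}{m}\Big)^m\sqrt d\,\log 2d.
\end{equation*}
In particular,
\begin{equation}\label{m=1}
N_f\Big(K,\frac{1}{35\sqrt d}\Big)\ll_{f,k} d^{3/2}\log 2d.
\end{equation}
\end{thm}

Choosing $m=\lceil 35^2dh^2\rceil$ gives
\begin{equation}\label{quadratic}
N_f(K,h)\ll_{f,k}\exp\big(Cdh^2\log(1/h)\big),\qquad d^{-1/2}\leq h\leq 1/50,
\end{equation}
with an absolute constant $C$. For small fixed $h$ this appears to be new even for the Weil height, where the bound $O(e^{2dh}d\log 2d)$ of Loher--Masser \cite{LM} has an exponent linear in $h$.

The first application is to the elliptic Lehmer problem in Galois extensions. Galateau and Mah\'e \cite{GM} deduced from \eqref{masser} that a point of infinite order which generates a Galois extension has height $\gg 1/d$. In the multiplicative group the correct exponent for elements of a Galois field is $1/2$, by Amoroso--Masser \cite{AM}. We obtain this exponent for all elliptic curves, the main case being that of curves without complex multiplication.

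\begin{thm}\label{galois}
Let $E/k$ be an elliptic curve and $\varepsilon>0$. If $K/k$ is Galois and $P\in E(K)$ has infinite order, then
\begin{equation*}
\hh(P)\gg_{E,k,\varepsilon}d^{-\frac12-\varepsilon}.
\end{equation*}
If $E$ has complex multiplication over $k$ and $E(k)$ is infinite, then $1/2$ cannot be replaced by a smaller number.
\end{thm}

It follows that Lehmer's inequality $\hh(P)\gg 1/D$ holds for all points of infinite order and degree $D$ whose Galois closure has degree at most $D^{2-\varepsilon}$. With no hypothesis on the field, it holds outside a subgroup of bounded rank.

\begin{thm}\label{rank}
Let $E/k$ be an elliptic curve. There is a constant $c=c(E,k)>0$ such that for every finite extension $K$ of $k$ and all $\Z$-linearly independent $P_1,\ldots,P_j\in E(K)$ one has
\begin{equation}\label{product}
\hh(P_1)\cdots\hh(P_j)\geq \frac{c}{(35j\sqrt d)^{j}\,d^{3}(\log 2d)^{2}}.
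\end{equation}
For a suitable $c'=c'(E,k)>0$, the points of $E(K)$ of height at most $c'/d$ generate a group of rank at most $6$.
\end{thm}

For fixed $j$, the bound \eqref{product} produces a point of height $\gg d^{-1/2-3/j-\varepsilon}$ among any $j$ independent ones. The corresponding consequence of \eqref{masser} has the exponent $1+2/j$, which never reaches Lehmer's.

The last application uses large values of $m$. For a subgroup $U$ of $\mathcal{O}_K^\times$ let $\covol(U)$ be the Euclidean covolume, in its real span, of the lattice of vectors $(\log|\tau x|)_{\tau:K\to\C}$ with $x\in U$. Bertrand \cite{Be} asked whether $\covol(U)$ is bounded below in terms of the rank $j\geq 2$ of $U$ alone. Amoroso and David \cite{AD} showed that this is so for $j\geq 3$; see \cite{AD2}, \cite{CFS} for later work. Their theorem and that of Loher--Masser together give $\covol(U)^{1/j}\gg_\varepsilon j^{-\varepsilon}$.

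\begin{thm}\label{units}
There is an absolute constant $c>0$ such that $\covol(U)\geq (c/\log j)^{j/2}$ for every group of units $U$ of rank $j\geq 3$ in any number field.
\end{thm}

Only the logarithm could be removed here, since the full unit groups in an infinite class field tower have covolume at most $C^j$.

We should say what is not proved. Lehmer's problem itself is not solved here in any of its three settings, nor is Bertrand's question in rank $2$. For an individual curve without complex multiplication, the best exponent in Theorem \ref{galois} may be smaller than $1/2$.

\subsection{The box principle}\label{existing}

We recall the potential-theoretic proof of \eqref{masser}, see \cite{HS}, \cite{Ba}. For distinct $x,y\in\PP^1(K)$, the sum $\hh_f(x)+\hh_f(y)$ is a weighted sum of local Green functions $g(\sigma x,\sigma y)$ over the embeddings $\sigma$ of $K$. Each complex embedding has weight $1/d$. By an inequality going back to Mahler and Elkies, the mean of each Green function over the pairs formed from $N$ distinct points is at least $-O(N^{-1}\log N)$.

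Now fix one complex embedding $\sigma$. By the box principle, a fixed proportion of any set of points is sent by $\sigma$ into one small disc, on which $g\geq 1$. If these points number $N$ and have height at most $h$, then
\begin{equation*}
2h\geq \frac1d-O\Big(\frac{\log N}{N}\Big),
\end{equation*}
and \eqref{masser} follows. One can do the same at $m$ embeddings simultaneously and gain $m/d$, but this costs a factor exponential in $m$. With polynomially many points the argument therefore ends at $h\asymp d^{-1}\log d$.

\subsection{The method of this paper}\label{ours}

We use a slight correlation at all the embeddings in place of a strong correlation at a few. The complex embeddings send $x\in\PP^1(K)$ to a point $(p_1(x),\ldots,p_d(x))$ of a product of $d$ unit spheres. On each sphere we move the centre of mass of the equilibrium measure of $f$ to the origin, a device due to Hersch \cite{He}. After a regularization in the spirit of Favre and Rivera-Letelier \cite{FRL}, the Green function is then the sum of $\frac13\langle p_i(x),p_i(y)\rangle$ and a positive semidefinite kernel. Up to a positive semidefinite remainder, distinct points of height at most $h$ thus satisfy
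\begin{equation*}
\frac1d\sum_{i=1}^d\langle p_i(x),p_i(y)\rangle\leq 7h.
\end{equation*}
This is the defining inequality of a spherical code in dimension $3d$, and such codes have polynomial size as long as $h\ll d^{-1/2}$.

The remainder need not be small or of one sign, so we cannot simply quote a bound for codes. However, Delsarte's linear programming method \cite{De} tests the inequality only against positive semidefinite kernels, and against these the remainder contributes with the favourable sign. Our test kernel is a two-term version of those of McEliece--Rodemich--Rumsey--Welch \cite{MRRW} and Kabatiansky--Levenshtein \cite{KL}. We use the eigenvector formulation of \cite{BN} and \cite{NS}, and conclude by comparing rank and trace, as in Alon \cite{Al}.

\section{Some preliminaries on kernels and lattices}\label{prelim}

A \emph{kernel} on a set $X$ is a symmetric function $\Phi:X\times X\to\R$. We call it \emph{positive} if $\sum_{i,j}c_ic_j\Phi(x_i,x_j)\geq 0$ for all finite families $x_i\in X$, $c_i\in\R$. We write $\Phi\succeq\Psi$ if $\Phi-\Psi$ is positive; the sign $\leq$ always refers to values. Products of kernels are taken pointwise. Non-negative constants are positive, and sums and products of positive kernels are positive, the latter by Schur's theorem.

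For a probability measure $\mu$ on $X$ put
\begin{equation*}
\Phi^\mu(x,y)=\Phi(x,y)-\int\Phi(x,z)\,d\mu(z)-\int\Phi(y,z)\,d\mu(z)+\iint\Phi\,d\mu\,d\mu.
\end{equation*}
This operation is linear, and it annihilates kernels of the form $a(x)+a(y)$.

\begin{lemma}\label{centre}
If $\Phi$ is bounded, measurable and positive, then $\Phi^\mu$ is positive.
\end{lemma}

{\bf Proof.} Given $x_i$ and $c_i$, let $s=\sum c_i$, and let $z_1,\ldots,z_n$ be independent random points with law $\mu$. Apply the positivity of $\Phi$ to the points $x_i$ with weights $c_i$ together with the points $z_l$ with weights $-s/n$. The expectation of the resulting non-negative number is $\sum c_ic_j\Phi^\mu(x_i,x_j)+O(1/n)$. Let $n\to\infty$.\qed\\

The next lemma is standard, and is needed only for the applications.

\begin{lemma}\label{lattice}
Let $\Lambda$ be a Euclidean lattice of rank $j$ with at most $N$ vectors of length at most $s$. Then $\covol(\Lambda)\geq (s/\sqrt j)^j/N$.
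\end{lemma}

{\bf Proof.} A ball of radius $s/2$ contains a cube of side $s/\sqrt j$. By averaging, some translate of this ball contains at least $(s/\sqrt j)^j/\covol(\Lambda)$ points of $\Lambda$. Subtracting one of them from all of them gives as many vectors of length at most $s$.\qed

\section{Dynamical Green functions}\label{green}

For a place $v$ of $k$ let $\C_v$ be the completion of an algebraic closure of $k_v$, with the absolute value $|\cdot|_v$ that extends the usual real or $p$-adic one on $\Q$. Put $n_v=[k_v:\Q_v]$. Let $\delta=\deg f$, and lift $f$ to a pair $F$ of coprime binary forms of degree $\delta$ over $k$. We write $X,Y\in\C_v^2$ for representatives of $x,y\in\PP^1(\C_v)$, and $X\wedge Y$ for their determinant.

For finite $v$ let $\|\cdot\|_v$ be the maximum norm on $\C_v^2$. For infinite $v$ let $\|X\|_v$ be the Euclidean length of $\gamma_vX$, where $\gamma_v\in{\rm SL}_2(\C)$ will be chosen below. Define
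\begin{align*}
H_v(X)&=\lim_{n\to\infty}\delta^{-n}\log\|F^n(X)\|_v,\qquad r_v=\frac{\log|{\rm Res}(F)|_v}{\delta(\delta-1)},\\
g_v(x,y)&=-\log|X\wedge Y|_v+H_v(X)+H_v(Y)-r_v.
\end{align*}
These do not depend on $\gamma_v$. The functions $H_v$ are the local components of $\hh_f$. Hence for distinct $x,y\in\PP^1(K)$ the product formula gives
\begin{equation}\label{global}
\frac1d\sum_vn_v\sum_{\sigma:K\to\C_v}g_v(\sigma x,\sigma y)=\hh_f(x)+\hh_f(y),
\end{equation}
where $\sigma$ runs over the $[K:k]$ embeddings over $k$; see \cite{Ba}, \cite{BR1}.

Let $S$ consist of the infinite places and the finitely many finite places at which $F$ is not integral or ${\rm Res}(F)$ is not a unit. In terms of
\begin{equation*}
[x,y]_v=\frac{|X\wedge Y|_v}{\|X\|_v\|Y\|_v}\in[0,1],\qquad u_v(x)=H_v(X)-\log\|X\|_v,
\end{equation*}
we have
\begin{equation}\label{g}
g_v(x,y)=-\log[x,y]_v+u_v(x)+u_v(y)-r_v.
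\end{equation}
For $v\notin S$ both $u_v$ and $r_v$ vanish, so that $g_v\geq 0$.

Let $\mathsf{P}_v$ denote $\PP^1(\C)$ if $v$ is infinite, and the Berkovich projective line over $\C_v$ if $v$ is finite. It is a compact metrizable space containing $\PP^1(\C_v)$. We need the following known facts, for which see \cite[\S 3]{BR1}, \cite[Chapters 4, 8, 10]{BR2} and \cite[\S 6]{FRL}.
\begin{enumerate}
\item\label{holder} The function $u_v$ extends continuously to $\mathsf{P}_v$. There is $0<\kappa\leq1$ such that $|u_v(x)-u_v(y)|\ll[x,y]_v^\kappa$ for all $v\in S$ and $x,y\in\PP^1(\C_v)$.

\item\label{tree} For finite $v$, the function $[\cdot,\cdot]_v$ extends to a symmetric Borel function $\mathsf{P}_v\times\mathsf{P}_v\to[0,1]$, the spherical kernel, which satisfies the ultrametric inequality. For $x\in\PP^1(\C_v)$ and $0<\eta<1$, the disc $\{y\in\PP^1(\C_v):[x,y]_v\leq\eta\}$ defines a point $\zeta_{x,\eta}$ of its closure in $\mathsf{P}_v$, and $[\zeta_{x,\eta},z]_v=\max([x,z]_v,\eta)$ for all $z\in\mathsf{P}_v$.

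\item\label{mean} Extend $g_v$ to $\mathsf{P}_v$ by \eqref{g}. The equilibrium measure $\mu_v$ of $f$ is a probability measure on $\mathsf{P}_v$ with
\begin{equation*}
\int g_v(x,z)\,d\mu_v(z)=0\qquad\text{for all }x\in\mathsf{P}_v.
\end{equation*}
For infinite $v$ it has no atoms, and $\mu_v=\omega_v+dd^cu_v$, where $\omega_v$ is the normalized area form of the metric $[\cdot,\cdot]_v$.
\end{enumerate}
That $r_v$ is the correct constant in \eqref{mean} is due to DeMarco \cite{DM} at the infinite places and to Baker--Rumely \cite{BR1} in general.

It remains to choose $\gamma_v$. Let $p_v:\PP^1(\C)\to S^2\subset\R^3$ be $\gamma_v$ followed by stereographic projection to the unit sphere, so that
\begin{equation}\label{chord}
[x,y]_v^2=\tfrac12\big(1-\langle p_v(x),p_v(y)\rangle\big).
\end{equation}
A probability measure on $S^2$ without atoms can be moved by a M\"obius transformation to one with centre of mass $0$, see \cite{He}, \cite{DE}. We fix $\gamma_v$ so that
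\begin{equation}\label{balanced}
\int p_v\,d\mu_v=0.
\end{equation}
None of these data depend on $K$. Until the end of Section \ref{section proof}, implied constants depend only on $f$ and $k$.

\section{Local and global kernels}\label{local section}

\begin{lemma}\label{local}
Let $v\in S$ and $0<\eta\leq1/2$. There is a kernel $W_v$ on $\PP^1(\C_v)$ with the following properties.

{\rm (a)} $W_v\succeq0$ if $v$ is finite, and $W_v\succeq\frac13\langle p_v(\cdot),p_v(\cdot)\rangle$ if $v$ is infinite.

{\rm (b)} $W_v(x,x)\ll\log(1/\eta)$.

{\rm (c)} $W_v(x,y)\leq g_v(x,y)+O(\eta^\kappa)$ for $x\neq y$.
\end{lemma}

{\bf Proof.} We drop the index $v$. On $\mathsf{P}$ define
\begin{equation*}
\Phi(x,y)=\begin{cases}-\log\max([x,y],\eta),& v\text{ finite};\\
-\frac12\log([x,y]^2+\eta^2),& v\text{ infinite},\end{cases}
\end{equation*}
and let $W$ be the restriction of $\Phi^\mu$ to $\PP^1(\C_v)$. Since $|\Phi|\leq\log(1/\eta)$, part (b) is clear.

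(a) For finite $v$ we have
\begin{equation*}
\Phi(x,y)=\int_\eta^1{\bf 1}_{[x,y]<s}\,\frac{ds}{s}.
\end{equation*}
The relation $[x,y]<s$ is symmetric and transitive by \eqref{tree}. On a finite set its matrix therefore consists of disjoint diagonal blocks of ones, and zeros elsewhere. So $\Phi$ is positive, and Lemma \ref{centre} applies.

For infinite $v$ put $t(x,y)=\langle p(x),p(y)\rangle$ and $a=1+2\eta^2\in(1,3/2]$. By \eqref{chord},
\begin{equation*}
\Phi=\frac12\log\frac2a+\sum_{n\geq1}\frac{t^n}{2na^n}.
\end{equation*}
Every term is a positive kernel and $1/(2a)\geq1/3$, so $\Phi-t/3$ is positive. We have $t^\mu=t$ by \eqref{balanced}. Thus $\Phi^\mu-t/3=(\Phi-t/3)^\mu$ is positive by Lemma \ref{centre}.

(c) Let $\Phi_0(x,y)=-\log[x,y]\in[0,\infty]$. By \eqref{g} and \eqref{mean},
\begin{equation}\label{potential}
\int\Phi_0(x,z)\,d\mu(z)=r-u(x)-\int u\,d\mu\qquad(x\in\mathsf{P}).
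\end{equation}
In particular these integrals are bounded, and $\Phi_0^\mu=g$. The difference $\Delta=\Phi_0-\Phi$ takes non-negative values. For distinct $x,y\in\PP^1(\C_v)$ it follows that
\begin{equation*}
g(x,y)-W(x,y)=\Delta^\mu(x,y)\geq-\int\Delta(x,z)\,d\mu(z)-\int\Delta(y,z)\,d\mu(z).
\end{equation*}
It suffices to show that $\int\Delta(x,z)\,d\mu(z)\ll\eta^\kappa$ for $x\in\PP^1(\C_v)$.

For finite $v$ we have $\Phi(x,z)=\Phi_0(\zeta_{x,\eta},z)$ by \eqref{tree}. By \eqref{potential} the integral equals $u(\zeta_{x,\eta})-u(x)$, which is $O(\eta^\kappa)$ by \eqref{holder}.

For infinite $v$ let $B_s=\{z:[x,z]\leq s\}$. For small $s$ choose a smooth function $0\leq\chi\leq1$, equal to $1$ on $B_s$ and supported in $B_{2s}$, such that $dd^c\chi$ has total variation $O(1)$. By \eqref{holder} and \eqref{mean},
\begin{equation*}
\mu(B_s)\leq\int\chi\,\omega+\int(u-u(x))\,dd^c\chi\ll s^\kappa.
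\end{equation*}
For the remaining $s$ the bound $\mu(B_s)\ll s^\kappa$ is trivial. Since $\Delta(x,z)=\frac12\log(1+\eta^2[x,z]^{-2})$, we obtain
\begin{equation*}
\int\Delta(x,z)\,d\mu(z)=\int_0^\infty\mu(B_s)\frac{\eta^2}{s(s^2+\eta^2)}\,ds\ll\eta^\kappa.
\end{equation*}
This completes the proof.\qed\\

We now add up the local kernels.

\begin{prop}\label{kernel}
For every finite extension $K$ of $k$ there are maps $p_1,\ldots,p_d:\PP^1(K)\to S^2$ and a kernel $V$ on $\PP^1(K)$ such that
\begin{equation}\label{dominate}
V\succeq\frac1d\sum_{i=1}^d\langle p_i(\cdot),p_i(\cdot)\rangle,
\end{equation}
$V(x,x)\ll\log 2d$ for all $x$, and
\begin{equation}\label{offdiag}
V(x,y)\leq3\hh_f(x)+3\hh_f(y)+\frac{1}{35\sqrt d}\qquad(x\neq y).
\end{equation}
\end{prop}

{\bf Proof.} Put
\begin{equation*}
V(x,y)=\frac3d\sum_{v\in S}n_v\sum_{\sigma:K\to\C_v}W_v(\sigma x,\sigma y).
\end{equation*}
The total weight in this sum is at most $3|S|$. List the maps $p_v\circ\sigma$ for infinite $v$, each repeated $n_v$ times. The list has $[k:\Q][K:k]=d$ entries, which we call $p_1,\ldots,p_d$, and \eqref{dominate} follows from Lemma \ref{local}(a).

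By Lemma \ref{local}(c), the identity \eqref{global}, and the inequality $g_v\geq0$ for $v\notin S$, we have $V(x,y)\leq3\hh_f(x)+3\hh_f(y)+O(\eta^\kappa)$ for $x\neq y$. Take $\eta=\eta_0d^{-1/(2\kappa)}$, with $\eta_0$ small in terms of $f$ and $k$. This gives \eqref{offdiag}, and the diagonal bound follows from Lemma \ref{local}(b).\qed

\section{A linear programming bound}\label{LP section}

This section involves no arithmetic.

\begin{prop}\label{LP}
Let $A$ be a non-empty finite set, let $p_1,\ldots,p_d:A\to S^2$ be maps, and let $V$ be a kernel on $A$ satisfying \eqref{dominate}. For an integer $1\leq m\leq d$ put
\begin{equation*}
\lambda=\sqrt{m(d+1-m)/3}.
\end{equation*}
Suppose that $V(x,x)\leq L$ for all $x$, and that $V(x,y)\leq\lambda/(2d)$ for all $x\neq y$. Then
\begin{equation*}
|A|\leq4L\sqrt d\;3^m\binom{d+1}{m}.
\end{equation*}
\end{prop}

{\bf Proof.} Let $t_i(x,y)=\langle p_i(x),p_i(y)\rangle$. This is a positive kernel of rank at most $3$, equal to $1$ on the diagonal. For unit vectors $p,q\in\R^3$ we have
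\begin{equation*}
\langle p,q\rangle^2-\tfrac13={\rm tr}\big((pp^{\top}-\tfrac13I)(qq^{\top}-\tfrac13I)\big),
\end{equation*}
an inner product of symmetric matrices. Hence
\begin{equation}\label{square}
t_i^2\succeq1/3.
\end{equation}

For $J\subseteq\{1,\ldots,d\}$ write $t^J=\prod_{i\in J}t_i$, and put $e_l=\sum_{|J|=l}t^J$, so that $e_0=1$. Every monomial in the $t_i$ is a positive kernel. Expanding the products, discarding monomials and using \eqref{square}, we find
\begin{equation}\label{up down}
e_1e_{m-1}\succeq me_m,\qquad e_1e_m\succeq\sum_{|J|=m-1}\ \sum_{i\notin J}t_i^2t^J\succeq\frac{d+1-m}{3}\,e_{m-1}.
\end{equation}
Consider the positive kernel
\begin{equation*}
Q=e_{m-1}+\frac m\lambda e_m.
\end{equation*}
By \eqref{up down} and the definition of $\lambda$, we have $e_1Q\succeq me_m+\lambda e_{m-1}=\lambda Q$. Moreover $dV\succeq e_1$ by hypothesis. Therefore
\begin{equation*}
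(dV-\lambda)Q^2=(dV-e_1)\cdot Q^2+(e_1Q-\lambda Q)\cdot Q
\end{equation*}
is a positive kernel, and the sum of its values over $A\times A$ is non-negative.

The kernel $Q$ takes a constant value $Q_0>0$ on the diagonal. The assumptions on $V$ give $dV(x,y)-\lambda\leq-\lambda/2+dL\,{\bf 1}_{x=y}$ for all $x,y\in A$. We conclude that
\begin{equation}\label{upper}
\frac\lambda2\sum_{x,y\in A}Q(x,y)^2\leq dL\,|A|\,Q_0^2.
\end{equation}

On the other hand, $t^J$ has rank at most $3^{|J|}$. So the matrix $Q$ has rank at most
\begin{equation*}
3^{m-1}\binom{d}{m-1}+3^m\binom dm\leq R:=3^m\binom{d+1}{m}.
\end{equation*}
Its trace is $|A|Q_0$. The Cauchy--Schwarz inequality, applied to its non-zero eigenvalues, yields
\begin{equation}\label{lower}
\sum_{x,y\in A}Q(x,y)^2\geq\frac{|A|^2Q_0^2}{R}.
\end{equation}
Together, \eqref{upper} and \eqref{lower} give $|A|\leq2dLR/\lambda$. Finally $m(d+1-m)\geq d$, so $2d/\lambda\leq2\sqrt{3d}\leq4\sqrt d$.\qed

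\section{Proof of Theorem \ref{main}}\label{section proof}

Let $h=\frac{1}{35}\sqrt{m/d}$, and let $A$ be the set of $x\in\PP^1(K)$ with $\hh_f(x)\leq h$. It is finite by Northcott's theorem, and we may assume that it is not empty. Restrict the maps and the kernel of Proposition \ref{kernel} to $A$. Since $m\geq1$, the bound \eqref{offdiag} gives
\begin{equation*}
V(x,y)\leq7h=\frac15\sqrt{\frac md}\qquad(x\neq y).
\end{equation*}
Since $m\leq(d+1)/2$ we have $\lambda\geq\sqrt{md/6}$, and thus
\begin{equation*}
\frac{\lambda}{2d}\geq\frac{1}{\sqrt{24}}\sqrt{\frac md}>\frac15\sqrt{\frac md}.
\end{equation*}
Proposition \ref{LP} therefore applies with $L\ll\log2d$. It remains to note that
\begin{equation*}
3^m\binom{d+1}{m}\leq\Big(\frac{3e(d+1)}{m}\Big)^m\leq\Big(\frac{17d}{m}\Big)^m.
\end{equation*}
This proves the theorem.\qed

\section{Proofs of Theorems \ref{galois}, \ref{rank} and \ref{units}}\label{applications}

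{\bf Proof of Theorem \ref{rank}.} The $x$-coordinate is at most two-to-one. By \eqref{m=1}, the number $N$ of points of $E(K)$ of height at most $h=1/(35\sqrt d)$ satisfies $N\ll d^{3/2}\log2d$. Let $\Lambda$ be the lattice generated by $P_1,\ldots,P_j$, with squared length $\hh$. Hadamard's inequality and Lemma \ref{lattice} give
\begin{equation*}
\hh(P_1)\cdots\hh(P_j)\geq\covol(\Lambda)^2\geq(h/j)^jN^{-2},
\end{equation*}
which is \eqref{product}. For $j=7$ the right hand side is $\gg d^{-13/2}(\log2d)^{-2}\gg d^{-7}$. If $c'$ is small enough, there are thus no seven independent points of height at most $c'/d$.\qed\\

{\bf Proof of Theorem \ref{galois}.} As in \cite{AD}, \cite{AM} and \cite{GM}, we distinguish cases according to the rank of the group generated by the conjugates. Implied constants may depend on $E$, $k$ and $\varepsilon$, and we assume $\varepsilon\leq1$. Replacing $k$ and $K$ by their composita with a fixed field of degree at most $2$, we may suppose that all endomorphisms of $E$ are defined over $k$.

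Fix an integer $j\geq4/\varepsilon$, and let $\Gamma\subseteq E(K)$ be the group generated by the conjugates of $P$ over $k$. These all have the same height. If $\Gamma$ has rank at least $j$, then $j$ of them are independent, and \eqref{product} gives $\hh(P)\gg d^{-1/2-4/j}$, as required.

Suppose that the rank is less than $j$. Let $H$ be the kernel of the action of $\Gal(K/k)$ on $\Gamma/\Gamma_{\rm tors}$, and let $K_1$ be its fixed field. A finite group of invertible integer matrices injects under reduction modulo $3$, so $[K_1:k]\leq3^{j^2}$. Writing $T=E(K)_{\rm tors}$, we have
\begin{equation}\label{cocycle}
\tau P-P\in T\qquad(\tau\in H).
\end{equation}

Assume first that $E$ has no complex multiplication, and let $n$ be the exponent of $T$. By \eqref{cocycle}, the point $nP$ lies in $E(K_1)$. It has infinite order and bounded degree, so Northcott's theorem gives $\hh(P)\gg n^{-2}$. By Serre's open image theorem \cite{Se}, there is an integer $n_0=n_0(E,k)$ such that the image of Galois in $\GL_2(\widehat{\Z})$ contains every matrix congruent to the identity modulo $n_0$. Choose $B\in T$ of order $n$ and complete it to a basis $B,B'$ of $E[n]$. Then $B+n_0B'$ is a conjugate of $B$, and it lies in $E(K)$ because $K/k$ is Galois. Hence $E(K)$ contains $n_0E[n]=E[n']$, where $n'=n/(n,n_0)$. By Serre's theorem again,
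\begin{equation*}
d\geq[k(E[n']):k]\gg|\GL_2(\Z/n'\Z)|\gg n^{4-\varepsilon}.
\end{equation*}
It follows that $\hh(P)\gg d^{-2/(4-\varepsilon)}\geq d^{-1/2-\varepsilon}$.

Now assume that $E$ has complex multiplication. Then $K_0=k(T)$ is abelian over $k$. Let $t=[K_0K_1(P):K_0K_1]$, so that $t[K_0:k]\leq d$. By \eqref{cocycle}, and by \eqref{masser} applied to $K_0$, we have $t\leq|T|\ll[K_0:k]\log2d$. Consequently $t^2\ll d\log2d$, and
\begin{equation*}
[k^{\rm ab}(P):k^{\rm ab}]\leq[K_0(P):K_0]\leq t[K_1:k]\ll(d\log2d)^{1/2}.
\end{equation*}
Ratazzi \cite{Ra} has shown that every point of infinite order on a curve with complex multiplication satisfies $\hh(P)\gg[k^{\rm ab}(P):k^{\rm ab}]^{-1-\varepsilon}$. This gives $\hh(P)\gg d^{-1/2-\varepsilon}$ once more.

For the last assertion, let $P_0\in E(k)$ have infinite order, choose $P$ with $nP=P_0$, and put $K=k(E[n],P)$. This field is Galois over $k$. Complex multiplication over $k$ gives $[k(E[n]):k]\leq n^2$, whence $[K:k]\leq n^4$. Thus $\hh(P)=\hh(P_0)/n^2\ll d^{-1/2}$, and $d\to\infty$ with $n$ by Northcott's theorem.\qed\\

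{\bf Proof of Theorem \ref{units}.} All constants in this proof are absolute. Let $h(x)$ be the Weil height and $\ell(x)=(\log|\tau x|)_\tau\in\R^d$. For a unit $x$ we have $\sum_\tau|\log|\tau x||=2dh(x)$, so that
\begin{equation}\label{length}
\|\ell(x)\|_2\geq2\sqrt d\,h(x).
\end{equation}

Suppose first that $j\leq d^{2/7}$. By Minkowski's second theorem there are multiplicatively independent $x_1,\ldots,x_j\in U$ with $\prod\|\ell(x_i)\|_2\leq j^{j/2}\covol(U)$. The theorem of Amoroso--David \cite{AD} states that the product of the heights of $n$ multiplicatively independent elements of $K$ is $\gg_{n,\varepsilon}d^{-1-\varepsilon}$. Divide the $x_i$ into at most $j/3$ groups of size $3$, $4$ or $5$, and apply this to each group with $\varepsilon=1/14$. We obtain $\prod h(x_i)\geq(c_1d^{-5/14})^j$. By \eqref{length},
\begin{equation*}
\covol(U)\geq\big(2c_1d^{1/7}/\sqrt j\,\big)^j\geq(2c_1)^j.
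\end{equation*}

Now let $j>d^{2/7}$, and put $m=\lceil j/\log(17d)\rceil$. Since $3\leq j<d$, we have $m\leq d/4+1\leq(d+1)/2$. By \eqref{length}, a unit with $\|\ell(x)\|_2\leq s:=\frac{2}{35}\sqrt m$ has height at most $\frac1{35}\sqrt{m/d}$. Theorem \ref{main}, for $f(z)=z^2$ and $k=\Q$, bounds the number of such units by
\begin{equation*}
O\big((17d)^m\sqrt d\log2d\big)=O\big(e^jd^{3/2}\log2d\big).
\end{equation*}
This is at most $C^j$, because $d<j^{7/2}$. Lemma \ref{lattice} gives
\begin{equation*}
\covol(U)\geq\Big(\frac{2}{35C}\sqrt{\frac mj}\,\Big)^j\geq\Big(\frac{c_2}{\log(17d)}\Big)^{j/2},
\end{equation*}
and $\log(17d)\ll\log j$.\qed

\section{Coda}\label{coda}

We close by locating the limit of the method. Choose $N$ points of $(S^2)^d$ independently and uniformly at random, and let $V=\frac1d\sum_it_i$, so that \eqref{dominate} holds and $V=1$ on the diagonal. By Hoeffding's inequality, a given pair of points has $V(x,y)>\rho$ with probability at most $\exp(-d\rho^2/2)$. For $N\leq\exp(d\rho^2/4)$ there is therefore a configuration with $V(x,y)\leq\rho$ for all distinct $x$ and $y$.

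The properties listed in Proposition \ref{kernel} thus cannot, by themselves, make any exponent $\theta<1/2$ admissible, nor can they improve the power $h^2$ in \eqref{quadratic}. The factor $\log(1/h)$ in \eqref{quadratic} is the familiar gap between the random and the linear programming bounds for nearly orthogonal vectors, discussed in \cite{Al}. Further progress on the exponent will require more arithmetic information than is recorded in Proposition \ref{kernel}.

\begin{thebibliography}{MRRW}

\bibitem[Al]{Al} N. Alon, \emph{Perturbed identity matrices have high rank: proof and applications}, Combin. Probab. Comput. \textbf{18} (2009), 3--15.

\bibitem[AD1]{AD} F. Amoroso, S. David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. Reine Angew. Math. \textbf{513} (1999), 145--179.

\bibitem[AD2]{AD2} F. Amoroso, S. David, \emph{Covolumes, unit\'es, r\'egulateur: conjectures de D. Bertrand et F. Rodriguez-Villegas}, Ann. Math. Qu\'e. \textbf{45} (2021), 1--18.

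\bibitem[AM]{AM} F. Amoroso, D. Masser, \emph{Lower bounds for the height in Galois extensions}, Bull. Lond. Math. Soc. \textbf{48} (2016), 1008--1012.

\bibitem[Ba]{Ba} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem[BR1]{BR1} M. Baker, R. Rumely, \emph{Equidistribution of small points, rational dynamics, and potential theory}, Ann. Inst. Fourier \textbf{56} (2006), 625--688.

\bibitem[BR2]{BR2} M. Baker, R. Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

\bibitem[BN]{BN} A. Barg, D. Nogin, \emph{Spectral approach to linear programming bounds on codes}, Probl. Inf. Transm. \textbf{42} (2006), 77--89.

\bibitem[Be]{Be} D. Bertrand, \emph{Duality on tori and multiplicative dependence relations}, J. Austral. Math. Soc. Ser. A \textbf{62} (1997), 198--216.

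\bibitem[CS]{CS} G. Call, J. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem[CFS]{CFS} T. Chinburg, E. Friedman, J. Sundstrom, \emph{A case of the Rodriguez Villegas conjecture}, with an appendix by F. Rodriguez Villegas, arXiv:1903.01384.

\bibitem[Da]{Da} S. David, \emph{Points de petite hauteur sur les courbes elliptiques}, J. Number Theory \textbf{64} (1997), 104--129.

\bibitem[DH]{DH} S. David, M. Hindry, \emph{Minoration de la hauteur de N\'eron--Tate sur les vari\'et\'es ab\'eliennes de type C.M.}, J. Reine Angew. Math. \textbf{529} (2000), 1--74.

\bibitem[De]{De} P. Delsarte, \emph{An algebraic approach to the association schemes of coding theory}, Philips Res. Rep. Suppl. \textbf{10} (1973).

\bibitem[DM]{DM} L. DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. \textbf{326} (2003), 43--73.

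\bibitem[DE]{DE} A. Douady, C. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986), 23--48.

\bibitem[FRL]{FRL} C. Favre, J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem[GM]{GM} A. Galateau, V. Mah\'e, \emph{Some consequences of Masser's counting theorem on elliptic curves}, Math. Z. \textbf{285} (2017), 613--629.

\bibitem[He]{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem[HS]{HS} M. Hindry, J. Silverman, \emph{On Lehmer's conjecture for elliptic curves}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91, Birkh\"auser, 1990, 103--116.

\bibitem[KL]{KL} G. Kabatiansky, V. Levenshtein, \emph{Bounds for packings on a sphere and in space}, Probl. Inf. Transm. \textbf{14} (1978), 1--17.

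\bibitem[Le]{Le} D. H. Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. \textbf{34} (1933), 461--479.

\bibitem[LM]{LM} T. Loher, D. Masser, \emph{Uniformly counting points of bounded height}, Acta Arith. \textbf{113} (2004), 277--297.

\bibitem[Ma]{Ma} D. Masser, \emph{Counting points of small height on elliptic curves}, Bull. Soc. Math. France \textbf{117} (1989), 247--265.

\bibitem[MRRW]{MRRW} R. McEliece, E. Rodemich, H. Rumsey, L. Welch, \emph{New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities}, IEEE Trans. Inform. Theory \textbf{23} (1977), 157--166.

\bibitem[NS]{NS} M. Navon, A. Samorodnitsky, \emph{Linear programming bounds for codes via a covering argument}, Discrete Comput. Geom. \textbf{41} (2009), 199--207.

\bibitem[Ra]{Ra} N. Ratazzi, \emph{Th\'eor\`eme de Dobrowolski--Laurent pour les extensions ab\'eliennes sur une courbe elliptique \`a multiplication complexe}, Int. Math. Res. Not. 2004, no. 58, 3121--3152.

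\bibitem[Se]{Se} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\end{thebibliography}

\end{document}
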